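\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notn}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Sq}{\mathrm{Sq}}
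\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\BSpin}{\mathrm{BSpin}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\ksp}{\mathrm{ksp}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\tors}{\mathrm{torsion}}
\newcommand{\cotensor}{\mathbin{\square}}

\begin{document}

\title{Generators and relations for the Spin cobordism ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Spin cobordism groups were computed by Anderson, Brown, and Peterson in 1967, but the ring structure has remained open. We give a presentation of the Spin cobordism ring by generators and relations, integrally and in all dimensions. We also construct explicit manifolds that generate it, most of them bundles of quaternionic projective spaces. At the prime 2, we go on to determine the Spin$^c$ cobordism ring and the structure of Spin$^h$ cobordism as a module over Spin cobordism, again with explicit generators.
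\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The unoriented and oriented cobordism rings are understood completely, both as abstract rings and in terms of manifolds that generate them \cite{Wal60,Sto68}. The picture for the Spin cobordism ring $\Omega:=\pi_*\MSpin$ is incomplete. Anderson, Brown, and Peterson found its additive structure by splitting $\MSpin$ at 2 \cite{ABP67}, and Stong computed the ring $\Omega/\tors$ \cite{Sto66}. The splitting says little about products, however, and its Eilenberg--Mac Lane summands are counted rather than constructed. The ring structure has therefore remained open \cite{Lau03,AS24,BDKM26}, and to our knowledge no explicit set of generating manifolds has been given. Buchanan and McKean met the same obstacle after splitting $\MSpin^h$. They ask for the $\Omega$-module structure of Spin$^h$ cobordism and for explicit generators \cite[\S 10]{BM23}.

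The purpose of this article is to solve these problems. The answer is phrased in terms of one polynomial algebra with two operators. Let $\AH(t)\in\F[[t]]$ be the reduction of the Artin--Hasse series $\exp(\sum_r t^{2^r}/2^r)$, and set
\[g(t):=\prod_{n\geq 1}\AH(u_nt^n)\in\F[u_1,u_2,\ldots][[t]],\qquad |u_n|=n.\]
Define operators $D_1,D_2$ on $\F[u_1,u_2,\ldots]$ by requiring that, modulo $\varepsilon^3$, the map $1+\varepsilon D_1+\varepsilon^2D_2$ be a ring homomorphism taking $g(t)$ to $g(t+\varepsilon t^2)$. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. For $n\geq 4$ not of the form $2^k+1$, let $q_n$ be $u_n$, $u_{n/2}^2$, or $u_{n/4}^4$ according as $\alpha(n)\geq 3$, $\alpha(n)=2$, or $\alpha(n)=1$. Then $D_1$ and $D_2$ act on
\[B:=\F[q_n]/(q_4,q_6,q_7,q_{15},q_{31},\ldots)=\F[q_n\mid n\geq 8,\ n\neq 2^k\pm1].\]
Write $\Theta:=D_2^3$. In Definitions~\ref{def:joker} and~\ref{def:z} we give formulas for elements $a_i,b_i,c_i,d_i,e_i\in B$ of degrees $4i-2,\ldots,4i+2$ (for odd $i\geq 3$) and $z_n\in B$ of degree $4n$ (for even $n\geq 2$). Set $a_1=\cdots=e_1=0$ and
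\[z_{ij}:=c_ic_j+a_ie_j+e_ia_j+b_id_j+d_ib_j.\]

\begin{thm}\label{thm:ring}
As a commutative ring, $\Omega$ is generated by the following classes $X$, where $n\geq 2$ is even, $i,j\geq 1$ are odd, and $b\in B$ is homogeneous:
\[\begin{array}{c|cccccc}
X&\eta&Z_n&A_i&K_i&Z_{ij}=Z_{ji}&\tau(b)\\ \hline
|X|&1&4n&4i-2&4i&4i+4j&|b|-6\\
\rho(X)&0&z_n&a_i&0&z_{ij}&\Theta b
\end{array}\]
A complete set of relations is
\begin{gather}
\begin{gathered}
2\eta=2A_i=0,\qquad \eta^2=A_1,\qquad \eta A_i=\eta K_i=A_iK_j=0,\\
K_iK_j=4Z_{ij},\qquad K_iZ_{jk}=K_jZ_{ik},
\end{gathered}\label{eq:R1}\\[1ex]
\begin{aligned}
A_iA_j&=\tau(c_ie_j),\\
A_iZ_{jk}-A_jZ_{ik}&=\tau\big((c_ie_j+e_ic_j)e_k\big),\\
Z_{ij}Z_{kl}-Z_{ik}Z_{jl}&=\tau\big(e_id_jd_ke_l+(c_ie_l+e_ic_l)e_je_k\big),
\end{aligned}\label{eq:R2}\\[1ex]
\begin{gathered}
\tau(b+b')=\tau(b)+\tau(b'),\qquad\tau(D_1b)=\tau(D_2b)=\tau(1)=\tau(e_i)=0,\\
X\cdot\tau(b)=\tau(\rho(X)b)\quad\text{for every generator }X.
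\end{gathered}\label{eq:R3}
\end{gather}
\end{thm}

Our second result gives manifolds. The group $\SO(3)$ acts on $\HP^{m-1}$ by scalar multiplication on the left. If $N$ carries an oriented 3-plane bundle $E$, let $Y_m(N)\to N$ be the associated $\HP^{m-1}$-bundle. We use the following bases:
\begin{itemize}
\item $S^2$ with $E=\mathcal O(1)\oplus\R$, and $S^2\times S^2$ with $E=\mathcal O(1,1)\oplus\R$;
\item $\HP^2$, with $E$ the adjoint bundle of the tautological $\mathrm{Sp}(1)$-bundle;
\item $G_\kappa:=\mathrm{Gr}_2(\R^{4\kappa+2})$ for $\kappa\geq 1$, with $E=S\oplus\det S$ and $S$ the tautological bundle.
\end{itemize}

\begin{thm}\label{thm:manifolds}
The ring $\Omega$ is generated by the following manifolds, where $m,m'\geq 3$ are odd.
\begin{enumerate}[(i)]
\item The non-bounding circle, a K3 surface, any Spin $8$-manifold with $\hat A=1$, and $\HP^{2^k}$ for $k\geq 1$.
\item $Y_m(S^2)$, $Y_m(S^2\times S^2)$, $Y_m(\HP^2)$, $Y_m(G_\kappa)$, and $Y_m(G_1)\times_{G_1}Y_{m'}(G_1)$.
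\item The manifolds $R(P)$ of Definition~\ref{def:R}, which are fiber products of bundles $Y_m$ over explicit real complete intersections.
\item The smooth hypersurfaces of bidegree $(1,2)$ in $\CP^a\times\CP^b$, for $a\geq 2$ even and $b\geq 3$ odd.
\end{enumerate}
Except on the circle, any choice of Spin structures will do.
\end{thm}

For example, Milnor asked for a Spin 24-manifold whose Pontryagin number $s_6(p)$ is odd \cite{Mil65}. Existence follows from \cite{ABP67}, and Abdallah and Salch computed the unoriented cobordism class of an example \cite{AS24}. The $\HP^4$-bundle $Y_5(G_1)$ over $\mathrm{Gr}_2(\R^6)$ is such a manifold.

Finally, we treat the cobordism ring $\Omega^c:=\pi_*\MSpin^c$ and the $\Omega$-module $\Omega^h:=\pi_*\MSpin^h$. Away from 2 these are free $\Omega[1/2]$-modules by the Thom isomorphism, so the problem is at 2. There we determine both in all degrees and give explicit generators (Theorems~\ref{thm:spinc} and~\ref{thm:spinh}).

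\begin{rem}
The closest earlier results are the following. Giambalvo and Pengelley described $H_*\MSpin$ as a comodule algebra and drew some consequences for products in $\Omega$ \cite{GP84}. The description of $H_*\MSpin$ by an algebra such as $B$ goes back to them, and is central to Stolz's work \cite{Stz92}. The coordinates $u_n$ come from Husemoller \cite{Hus71} and Baker \cite{Bak85}. Laures determined the multiplicative structure of $\MSpin$ after $K(1)$-localization, which discards the Eilenberg--Mac Lane summands \cite{Lau03}. Abdallah and Salch computed $\Omega^c/2$ through degree 33, and in all degrees up to $F$-isomorphism \cite{AS24}. Stolz proved that the kernel of $\Omega\to\pi_*\ko$ consists of $\HP^2$-bundles, without constructing their bases \cite{Stz92}. See \cite{BDKM26} for rational generators and a survey of known generators.

The model for the classes $\tau(b)$ is Wall's description of the torsion in oriented cobordism as the image of a derivation \cite{Wal60}. We do not claim that our generators or relations are minimal.
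\end{rem}

\subsection{Outline}
The article is organized as follows.
\begin{itemize}
\item Section~\ref{sec:facts} states the results that we take from the literature.
\item Section~\ref{sec:homology} relates $B$ to $H_*\MSpin$ and writes $\Omega$ as a fiber product.
\item Section~\ref{sec:bundles} computes characteristic numbers of the bundles $Y_m$ and shows that they generate $B$.
\item Section~\ref{sec:margolis} decomposes $B$ under the action of $D_1$ and $D_2$.
\item Sections~\ref{sec:ring} and~\ref{sec:manifolds} prove Theorems~\ref{thm:ring} and~\ref{thm:manifolds}.
\item Section~\ref{sec:spinch} treats Spin$^c$ and Spin$^h$ cobordism, and Section~\ref{sec:problems} lists two remaining problems.
\end{itemize}

\section{Quick facts about Spin cobordism}\label{sec:facts}

\begin{notn}
Homology and cohomology have $\F$ coefficients unless otherwise stated. Let $\A$ be the Steenrod algebra and $\A_1$ the subalgebra generated by $\Sq^1$ and $\Sq^2$. We write $D_1,D_2$ for the operations on homology dual to $\Sq^1,\Sq^2$. They satisfy the Cartan formula and the defining relations $D_1^2=0$ and $D_2^2=D_1D_2D_1$ of $\A_1$, so we regard homology groups as $\A_1$-modules. The top class of $\A_1$ is $\Theta=D_2^3$. The operations $Q_0=D_1$ and $Q_1=D_1D_2+D_2D_1$ are derivations of square zero.

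An element is \emph{invariant} if $D_1$ and $D_2$ kill it, and $N^{\A_1}$ denotes the invariants of $N$. Free modules are injective. If $N$ is free, then $N^{\A_1}=\Theta N$ and $\ker\Theta=D_1N+D_2N$.
\end{notn}

For $k=1,2,3$, let $T_k:=\Sigma^{-k}\mathrm{MSO}(k)$ and $M_k:=\MSpin\wedge T_k$. These are $\MSpin$, $\MSpin^c$, and $\MSpin^h$ \cite{FH21}. A class in $\pi_*M_k$ is represented by a closed manifold $N$, an oriented $k$-plane bundle $E$, and a Spin structure on $TN\oplus E$. Let $F$ be the fiber of $\ko\to H\F$.

\begin{thm}[{\cite{ABP67} for $k=1,2$; \cite{BM23,Mil23} for $k=3$}]\label{thm:ABP}
The groups $\pi_nM_k$ are finitely generated and have no odd torsion. At $2$, the spectrum $M_k$ is a wedge of suspensions of $H\F$ and of the following \emph{K-theoretic summands}, indexed by partitions $J$.
\begin{enumerate}[(i)]
\item For $k=1$: $\ko\langle 4|J|\rangle$ if $|J|$ is even and $\ko\langle 4|J|-2\rangle$ if $|J|$ is odd, where $J$ has no part equal to $1$.
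\item For $k=2$: $\Sigma^{4|J|}\ku$.
\item For $k=3$: $\Sigma^{4|J|}\ksp$ if $|J|$ is even and $\Sigma^{4|J|}F$ if $|J|$ is odd.
\end{enumerate}
\end{thm}

We use three standard properties of a K-theoretic summand $X$. First, $X$ has a map to a periodic K-theory spectrum that is injective on homotopy. Second, $H^*X$ is generated over $\A$ by classes killed by $\Sq^2\Sq^2\Sq^2$. Third, every primitive in $H_*X$ is spherical. Indeed, $H^*X$ is cyclic except in the case of $F$, where there are two generators and they detect $\pi_0F$ and $\pi_1F$.

\begin{thm}[Stong {\cite{Sto66}, \cite[Chapter XI]{Sto68}}]\label{thm:stong}
There is a polynomial subring $\cP=\Z[x_1,x_2,\ldots]$ of $\Omega\otimes\Q$, with $|x_i|=4i$, such that $\Omega/\tors$ equals $\cP_{8k}$ in degree $8k$ and $2\cP_{8k+4}$ in degree $8k+4$.
\end{thm}

We take $x_1=\frac12[\mathrm{K3}]$.

\begin{thm}[Adams--Margolis {\cite{AM71,Mar83}}]\label{thm:AM}
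Let $N\to N'$ be a map of bounded below $\A_1$-modules of finite type that induces isomorphisms on $Q_0$- and $Q_1$-homology. If $N$ has no free summand, then the map is split injective with free cokernel.
\end{thm}

\section{Homology of $\BSpin$ and $\MSpin$}\label{sec:homology}
Write $H_*\BO=\F[g_1,g_2,\ldots]$, where $g_i$ comes from $H_i\RP^\infty$. The equation $g(t)=1+\sum g_it^i$ defines new polynomial generators $u_n$. Since $\Sq\,t=t+t^2$ in $H^*\RP^\infty$, the operations $D_1,D_2$ are those of the introduction. For a virtual bundle $\xi$, let $g(\xi)$ be the multiplicative characteristic class with coefficients in $H_*\BO$ given by $g(w_1L)$ on line bundles $L$. Pairing $g(\xi)$ with a homology class pushes that class forward to $\BO$.

Define $\varpi_n$ by $tg'/g=\sum_{n\geq1}\varpi_nt^n$, so that $\varpi_{2^rj}=u_j^{2^r}$ for $j$ odd. Let $Q$ be $Q_0$ or $Q_1$, and let $d=1$ or $3$ accordingly. Then $Qg=t^{d+1}g'$. Dividing by $g$ and comparing coefficients gives
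\begin{equation}\label{eq:Q}
\sum_{2^r\mid n}u_{n/2^r}^{2^r-1}\,Qu_{n/2^r}=\varpi_{n-d}.
\end{equation}

Recall that $H^*\BSpin$ is a quotient of $H^*\BO$, polynomial on the $w_n$ with $n\geq 4$ and $n\neq 2^k+1$ \cite[Chapter XI]{Sto68}. The next two lemmas are essentially known \cite{GP84,Bak85,Stz92}. We prove them in the form that we need.

\begin{lem}\label{lem:bspin}
The subalgebra $H_*\BSpin\subset H_*\BO$ is $\F[q_n]$.
\end{lem}
\begin{proof}
The Hopf algebra $H_*\BO$ represents the group $1+tR[[t]]$ on $\F$-algebras $R$. This is a product of groups of Witt vectors, one for each odd $j$, with coordinates $u_j,u_{2j},u_{4j},\ldots$. As Frobenius is a homomorphism, $\F[q_n]$ is a sub-Hopf algebra. It has the same Poincar\'e series as $H_*\BSpin$. By Milnor--Moore, $H_*\BO$ is free over any sub-Hopf algebra, and the latter is determined by the ideal that its positive part generates. So it suffices to show that $g(\xi)\equiv1$ modulo the ideal $(q_n)$ whenever $\xi$ is Spin.

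Consider the factors $\AH(u_nt^n)$ one at a time. If $\alpha(n)\geq3$, then $u_n\equiv0$. If $\alpha(n)=2$, then $u_n^2\equiv0$ and the factor contributes $1+u_ns_n(w)$, where $s_n(w)$ is the power sum of the Stiefel--Whitney roots. This is a power of some $s_{2^k+1}(w)$. That class vanishes on $\BSpin$, because a non-zero primitive of odd degree is indecomposable. If $\alpha(n)=1$, then $u_n^4\equiv0$ and the factor contributes a polynomial in $w_1^n,w_2^n,w_3^n$ with constant term 1. These three classes vanish on $\BSpin$.
\end{proof}

\begin{lem}\label{lem:induced}
The operations $D_1,D_2$ descend to $B$, and the quotient map induces an isomorphism of comodule algebras $H_*\MSpin\cong\A_*\cotensor_{\A_{1*}}B$.
\end{lem}
\begin{proof}
The coaction on $H_*\mathrm{MO}$ takes $f(t):=tg(t)$ to $f(\sum\xi_jt^{2^j})$. Hence sending the conjugate Milnor generator $\zeta_j$ to the coefficient of $t^{2^j}$ in the compositional inverse of $f$ defines a map of comodule algebras $\A_*\to H_*\mathrm{MO}$. By Lagrange inversion, this coefficient is
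\[\operatorname{Res}\,(tf'/f)\,f^{-2^j}dt=\varpi_{2^j-1}=u_{2^j-1}.\]
Thus $C:=\F[q_4,q_6,q_7,q_{15},\ldots]$ is a subcomodule algebra of $H_*\MSpin$, isomorphic to $\F[\zeta_1^4,\zeta_2^2,\zeta_3,\ldots]=\A_*\cotensor_{\A_{1*}}\F$.

The Thom isomorphism for $\BSpin$ is $\A_1$-linear. The positive part $C_+$ is stable under $D_1$ and $D_2$ because $C$ vanishes in degrees 1 and 2. So $\A_1$ acts on $B=H_*\MSpin/(C_+)$. The resulting map $H_*\MSpin\to\A_*\cotensor_{\A_{1*}}B$ is a map of free $C$-modules that reduces to the identity of $B$ modulo $C_+$.
\end{proof}

\begin{notn}
Let $B_{(k)}:=B\otimes H_*T_k$, so that $B_{(1)}=B$ and $H_*M_k\cong\A_*\cotensor_{\A_{1*}}B_{(k)}$. Define
\[\rho:\pi_*M_k\to B_{(k)}^{\A_1}\]
by pushing $[N]$ forward along $(TN\oplus E,E):N\to\BSpin\times\BSO(k)$. This is the Hurewicz map followed by the inversion automorphism of $\BSpin$, which fixes the primitive classes $q_4,q_6,q_7,q_{15},\ldots$. The map $\rho$ respects products with classes in $\Omega$.

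Let $\ft\subset\pi_*M_k$ be the homotopy of the Eilenberg--Mac Lane summands. We write $\Lambda$, $\Lambda^c$, $\Lambda^h$ for $\pi_*M_k/\ft$ when $k=1,2,3$.
\end{notn}

\begin{prop}\label{prop:pullback}
The subgroup $\ft$ is an $\Omega$-submodule, $\rho$ is surjective, and $\rho$ restricts to an isomorphism $\ft\cong\Theta B_{(k)}$. Consequently $\pi_*M_k$ is the fiber product of
\[\pi_*M_k/\ft\xrightarrow{\ \bar\rho\ }B_{(k)}^{\A_1}/\Theta B_{(k)}\longleftarrow B_{(k)}^{\A_1}.\]
\end{prop}
\begin{proof}
There are no essential maps from $H\F$ to periodic K-theory. Hence a class in the 2-localization of $\pi_nM_k$ lies in $\ft$ if and only if it extends over $\Sigma^nH\F$, and $\ft$ is a submodule. The invariants of $B_{(k)}$ are the primitives of $H_*M_k$, all of which are spherical, so $\rho$ is onto. It is injective on $\ft$. Since $\A_*$ is free over $\A_1$, its unit lies in the image of $\Theta$, which gives $\rho(\ft)\subset\Theta B_{(k)}$.

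Conversely, suppose that $\Theta b\neq0$. Then $b$ generates a free $\A_1$-module. Inducing up gives a comodule map $\Sigma^n\A_*\to H_*M_k$ that takes 1 to the primitive corresponding to $\Theta b$. Suppose this primitive had a non-zero component in a K-theoretic summand $X$. Then the dual map $H^*X\to\Sigma^n\A$ would take one of the generators of $H^*X$ to 1. This is impossible, since $\Sq^2\Sq^2\Sq^2$ kills those generators. Thus $\Theta b\in\rho(\ft)$.
\end{proof}

To make use of this fiber product, we need explicit invariants and the rules for multiplying them. These come from geometry.

\section{Quaternionic projective bundles}\label{sec:bundles}

\begin{setup}\label{setup:Y}
Let $m\geq3$ be odd. Let $W$ be the tautological bundle over $\BSO(4)$, with Euler class $\chi$, and let $\Lambda^2W=E_+\oplus E_-$. As $\SO(4)$ acts on $\mathbb H$ by left and right multiplication, the universal bundle $Y_m(\BSO(3))$ is the sphere bundle of $W^{\oplus m}$. Its projection to $\BSO(3)$ classifies $E_+$, and its vertical tangent bundle is stably
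\[V=mW-E_-.\]
We have $w(E_\pm)=1+w_2(W)+w_3(W)$, so $V$ is Spin. With $\F$ or $\Q$ coefficients, the cohomology of the total space is $H^*\BSO(3)[\chi]/(\chi^m)$, and integration along the fiber extracts the coefficient of $\chi^{m-1}$. Rationally, $p_1(E_-)=p-4\chi$ with $p:=p_1(E_+)$.

Taking preimages in the total space and pushing forward along $V$ defines
\[y_m:H_*\BSO(3)\to H_{*+4m-4}\BSpin\to B.\]
This map is $\A_1$-linear because $V$ is Spin. It takes the basis dual to the monomials in $w_2,w_3$ to the coefficients of the power series
\begin{equation}\label{eq:series}
[w_4^{m-1}]\ \frac{\big(g(t_3)\,g(t_3+t_1)\,g(t_3+t_2)\,g(t_3+t_1+t_2)\big)^m}{g(t_1)\,g(t_2)\,g(t_1+t_2)}\in B[[w_2,w_3]].
\end{equation}
Here $w_2=t_1^2+t_1t_2+t_2^2$, $w_3=t_1t_2(t_1+t_2)$, $w_4=t_3^4+w_2t_3^2+w_3t_3$, and $[w_4^{m-1}]$ denotes the coefficient of $w_4^{m-1}$.
\end{setup}

\begin{defn}\label{def:joker}
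Let $a_m,b_m,c_m,d_m,e_m\in B$ be the coefficients of $w_2$, $w_3$, $w_2^2$, $w_2w_3$, $w_3^2$ in Equation~\ref{eq:series}.
\end{defn}

The Wu formula in $H^*\BSO(3)$ gives
\begin{equation}\label{eq:joker}
D_1b_m=a_m,\quad D_1e_m=d_m,\quad D_2c_m=a_m,\quad D_2d_m=b_m,\quad D_2e_m=c_m,
\end{equation}
and shows that the other values of $D_1$ and $D_2$ on these five classes vanish. The five-dimensional module defined by these rules is the \emph{joker}. It is indecomposable, and the middle class $c$ spans both its $Q_0$- and its $Q_1$-homology.

\begin{lem}\label{lem:numbers}
Let $m=2\mu+1$. Integration along the fiber has the following effect.
\begin{enumerate}[(i)]
\item For $n>2\mu$, the power sum $s_n(p)$ of the Pontryagin roots of $V$ goes to $Np^{n-2\mu}$, where $N$ is an integer congruent to $\binom{n-\mu-1}{\mu}$ modulo $2$.
\item The class $s_n(w)$ of $V$ goes to $\sum\frac{(a+b+m-1)!}{a!\,b!\,(m-1)!}\,w_2^aw_3^{b+1}$, summed over $2a+3b+4(m-1)=n-3$.
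\end{enumerate}
\end{lem}
\begin{proof}
For (i), we have $s_n(p)=m(t_1^{2n}+t_2^{2n})-(p-4\chi)^n$, where $t_1t_2=\chi$ and $u:=t_1+t_2$ satisfies $u^2=p$. The last term contributes an even number. Modulo 2,
\[\sum_l(t_1^l+t_2^l)T^l=\frac{uT}{1+uT+\chi T^2},\]
and the coefficient of $\chi^{2\mu}$ is $uT^{4\mu+1}(1+uT)^{-2\mu-1}$. Taking $l=2n$ gives $\binom{2n-2\mu-1}{2\mu}\equiv\binom{n-\mu-1}{\mu}$.

For (ii), the classes of $E_-$ do not involve $w_4$. For $W$, Newton's formula reads $\sum s_n(w)T^n=w_3T^3/(1+w_2T^2+w_3T^3+w_4T^4)$.
\end{proof}

The stable tangent bundle of $G_\kappa$ is $(4\kappa+2)S-S\otimes S$. It follows that $G_\kappa$ is a Spin manifold of dimension $8\kappa$, and that $p_1(TG_\kappa)=(4\kappa-2)p$ rationally, where $p=p_1(E)=p_1(S)$. It is doubly covered by a complex quadric, so we may orient it with $p^{2\kappa}[G_\kappa]=1$.

\begin{defn}\label{def:z}
Let $n\geq2$ be even. If $n$ is a power of 2, let $N_n:=\HP^n$. Otherwise write $n=2\mu+2\kappa$, where $\kappa$ is the largest power of 2 dividing $n/2$, and let $N_n:=Y_{2\mu+1}(G_\kappa)$. Set $z_n:=\rho[N_n]$. For odd $n\geq3$, set $z_n:=c_n$.
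\end{defn}

In the second case $\mu$ is a positive multiple of $2\kappa$, so $\binom{\mu+2\kappa-1}{\mu}$ is odd. By Lemma~\ref{lem:numbers}, $s_n(p)[N_n]$ is odd. For instance, $s_6(p)[Y_5(G_1)]=5\cdot105-15\cdot4^4=-3315$.

\begin{notn}
For $z\in H_*(\BSO;\Q)$, let $\bp(z):=\sum_Js_J(p)[z]\,\gamma^J\in\Q[\gamma_1,\gamma_2,\ldots]$ record its Pontryagin numbers. Applied to tangent bundles, $\bp$ identifies the ring $\Omega\otimes\Q$ with $\Q[\gamma_1,\gamma_2,\ldots]$. For example, $x_1=-24\gamma_1$.

Let $\varphi:H_*\BO\to\F[g_2,g_4,\ldots]$ be the quotient by all elements of odd degree. It kills the images of $Q_0$ and $Q_1$, and it induces a ring map on $B$. It records the values of a homology class on squares of polynomials in the $w_i$. On $\BSO$ we have $w_{2i}^2=p_i$ and $w_{2i+1}^2y^2=\Sq^1(w_{2i}w_{2i+1}y^2)$. So if $z$ is an integral class with reduction $\bar z$, then
\begin{equation}\label{eq:phi}
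\varphi(\bar z)=\bp(z)\bmod2,\qquad\text{where }\gamma_i=g_{2i}^2.
\end{equation}
\end{notn}

\begin{lem}\label{lem:independent}
The elements $\varphi(z_n)$ for $n\geq2$ are algebraically independent.
\end{lem}
\begin{proof}
If $n$ is not a power of 2, then $\varphi(z_n)$ is $\gamma_n$ plus decomposables in the $\gamma_i$. For even $n$ we have just seen this. For odd $n$, the class $c_n$ is the image under $y_n$ of the fundamental class of $(\CP^2,\mathcal O(1)\oplus\R)$, and Lemma~\ref{lem:numbers}(i) applies with $n=2\mu+1$. If $n=2^k$, then
\begin{equation}\label{eq:HP}
z_n=\big([t^n]\,g(t)^{n+1}\big)^4=(g_n+\text{decomposables})^4,
\end{equation}
so $\varphi(z_n)$ is the square of $\gamma_{n/2}$ plus decomposables. Thus the $\varphi(z_n)$ are obtained from a set of polynomial generators of $\F[\gamma_1,\gamma_2,\ldots]$ by squaring some of them.
\end{proof}

The next lemma is the reason that one family of bundles suffices in Theorem~\ref{thm:manifolds}.

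\begin{lem}\label{lem:generate}
The images of the maps $y_m$, for odd $m\geq3$, generate $B$ as an algebra.
\end{lem}
\begin{proof}
For each $n\geq8$ with $n\neq2^k\pm1$, we find an indecomposable of degree $n$ in some image. In these degrees, $B$ and $H_*\BSpin$ have the same indecomposables. A class is indecomposable if some primitive cohomology class is non-zero on it.

Suppose $\alpha(n)=1$. Then the constant term of Equation~\ref{eq:series} for $m=n/4+1$ is $z_{n/4}$. It is indecomposable by Equation~\ref{eq:HP}, since $H_*\BSpin$ contains all fourth powers.

Suppose $\alpha(n)=2$ and $n=4i$. As above, Lemma~\ref{lem:numbers}(i) gives an $m$ for which the primitive class $s_i(p)$ is non-zero on the image of $y_m$. In particular, $c_m\equiv q_{4m}$ modulo decomposables when $m=2^{k-2}+1$ and $k\geq3$. For this $m$, Equation~\ref{eq:Q} gives
\[D_2q_{4m}=(D_1u_{2m})^2=(u_{2m-1}+u_m\varpi_{m-1})^2=q_{2^k+2}\quad\text{in }B.\]
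So $a_m=D_2c_m$ is indecomposable. This covers the remaining degrees with $\alpha(n)=2$.

Finally suppose $\alpha(n)\geq3$. By Lemma~\ref{lem:numbers}(ii), we need $a,b\geq0$ and an even $j>0$ with pairwise disjoint binary expansions and $2a+3b+4j=n-3$. Write $n=2^r(2N+3)$. As $\alpha(N+1)\geq2$, some binary digit of $N$ below the leading one is zero, say the digit of $2^s$. If $r=0$, we can take $s\geq1$, since otherwise $N+2$ would be a power of 2 and so would $n+1$. Now take
\[j=2^{r+s},\qquad a=2^r(N-2^{s+1}),\qquad b=2^r-1.\qedhere\]
\end{proof}

\section{Margolis homology of $B$}\label{sec:margolis}
We now show that the classes of Section~\ref{sec:bundles} account for the entire non-free part of $B$.

\begin{lem}\label{lem:margolis}
Both $H_*(B;Q_0)$ and $H_*(B;Q_1)$ have the Poincar\'e series $\prod_{i\geq2}(1-t^{4i})^{-1}$.
\end{lem}
\begin{proof}
Let $Q$ and $d$ be as in Equation~\ref{eq:Q}. We sort the generators of $B$ into three families.
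\begin{enumerate}[(a)]
\item If $4\mid n$ and $\alpha(n)\leq2$, then $q_n$ is a square in $H_*\BO$ and hence a cycle.
\item If $n$ is even and $\alpha(n)\geq3$, then $\alpha(n-d)\geq3$ and $n-d\neq2^k-1$. By Equation~\ref{eq:Q}, we may replace the generator $q_{n-d}$ by $Qq_n$. The homology of $\F[q_n,Qq_n]$ is $\F[q_n^2]$.
\item What remains are the $q_{2^k+2}$ for $k\geq3$ and the generators $q_j$ with $j$ odd and $\alpha(j+d)\leq2$. For each $k\geq2$, put $j_1=2^k+1$ and $j_{r+1}=2j_r+d$, so that $j_r+d=2^{r-1}(j_1+d)$. As $k$ varies, the sequences $u_{j_1}^2,u_{j_2},u_{j_3},\ldots$ list each remaining generator once. Equation~\ref{eq:Q} gives $Qu_{j_{r+1}}=u_{j_r}^2$. So each sequence generates the tensor product over $r\geq1$ of the complexes $\F[u_{j_r}^2]\{1,u_{j_{r+1}}\}$, each of which has homology $\F$.
\end{enumerate}
By the K\"unneth theorem, the homology is polynomial on the classes $q_n$ from (a) and $q_n^2$ from (b). There is one of these in each degree $4i\geq8$.
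\end{proof}

\begin{lem}\label{lem:identities}
The class $z_{ij}$ is invariant, $\varphi(z_{ij})=\varphi(c_i)\varphi(c_j)$, and
\begin{align*}
a_ia_j&=\Theta(c_ie_j),\\
a_iz_{jk}+a_jz_{ik}&=\Theta\big((c_ie_j+e_ic_j)e_k\big),\\
z_{ij}z_{kl}+z_{ik}z_{jl}&=\Theta\big(e_id_jd_ke_l+(c_ie_l+e_ic_l)e_je_k\big).
\end{align*}
\end{lem}
\begin{proof}
The map $\varphi$ kills $a_i=Q_0b_i$, $b_i=Q_1e_i$, and $d_i=Q_0e_i$, which gives the formula for $\varphi(z_{ij})$. The other statements hold already in tensor powers of the joker. Write tensors as words, let $z=cc+ae+ea+bd+db$, and let $[w]$ be the sum of the distinct permutations of a word $w$. Equation~\ref{eq:joker} and the Cartan formula give $D_1z=D_2z=0$ and
\begin{align*}
\Theta(ce)&=aa,\\
\Theta(cee)&=az+[acc],\\
\Theta(ceee)&=a\big([aee]+[bde]\big)+c\big([ace]+[add]+[bcd]\big),\\
\Theta(ddee)&=[ab][de]+[ad]\big([be]+[cd]\big)+[bd]\big([ae]+[bd]\big)+dd[ac].
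\end{align*}
The values of $\Theta$ on $ece$, $eeec$, and $edde$ follow by permuting tensor factors. Adding $\Theta(cee)$ and $\Theta(ece)$ gives the second identity. Adding $\Theta(ceee)$, $\Theta(eeec)$, and $\Theta(edde)$ gives the third.
\end{proof}

\begin{notn}
Let $J$ be a partition with no part equal to 1. If $|J|$ is even, pair off its odd parts in some way. Let $z_J$ be the product of the $z_n$ for the even parts and the $z_{ij}$ for the pairs. If $|J|$ is odd, choose an odd part $i$ and let $J'$ consist of the other parts.
\end{notn}

\begin{prop}\label{prop:decomposition}
As an $\A_1$-module, $B$ is the direct sum of a free module, the trivial modules $\F\{z_J\}$ for $|J|$ even, and the jokers $z_{J'}\cdot\F\{a_i,b_i,c_i,d_i,e_i\}$ for $|J|$ odd.
\end{prop}
\begin{proof}
Map the abstract sum of these trivial modules and jokers to $B$. Both Margolis homologies of the source have the basis $z_J,z_{J'}c_i$. Under $\varphi$, these classes go to the distinct monomials in the $\varphi(z_n)$, which are linearly independent by Lemma~\ref{lem:independent}. Since $\varphi$ kills boundaries, the map is injective on both Margolis homologies. It is bijective on them by Lemma~\ref{lem:margolis}. Now apply Theorem~\ref{thm:AM}.
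\end{proof}

\begin{cor}\label{cor:invariants}
The following hold in $B$.
\begin{enumerate}[(i)]
\item The kernel of $\Theta$ is spanned by $D_1B$, $D_2B$, the $z_J$, and the $z_{J'}e_i$.
\item The quotient $B^{\A_1}/\Theta B$ has the basis $z_J,z_{J'}a_i$. It is concentrated in degrees $8k$ and $8k+2$, and $\varphi$ is injective on it in degree $8k$.
\item Suppose that $c$ has degree $8k+4$, that $D_1c=0$, and that $D_2c$ is invariant. Then $D_2c\in\Theta B$ if and only if $\varphi(c)=0$.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (i) and (ii) can be read off from the summands. For (iii), write $c=c'+f$, where $c'$ is a sum of classes $z_{J'}c_i$ and $f$ lies in the free summand. Then $f$ is a $Q_0$-boundary and $D_2f\in\Theta B$. So both conditions are equivalent to $c'=0$.
\end{proof}

\section{The Spin cobordism ring}\label{sec:ring}
It remains to describe the ring $\Lambda=\Omega/\ft$ and the map $\bar\rho$ of Proposition~\ref{prop:pullback}.

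\begin{notn}\label{notn:Yk}
Write the fiber integral of the total Pontryagin class of $V$ as $\sum_kY_m^{(k)}p^k$, with $Y_m^{(k)}\in\Q[\gamma_1,\gamma_2,\ldots]$. Thus $Y_m^{(0)}=[\HP^{m-1}]$. On $S^2\times S^2$ we have $p=2$, so $[Y_m(S^2\times S^2)]=2Y_m^{(1)}$. Hence $Y_m^{(1)}\in\cP$ by Theorem~\ref{thm:stong}. Its reduction modulo 2 is $\varphi(c_m)$.
\end{notn}

\begin{lem}\label{lem:P}
Elements of $\cP$ have integral Pontryagin numbers, and reduction modulo $2$ induces an isomorphism $\cP/(2,x_1)\cong\F[\varphi(z_2),\varphi(z_3),\ldots]$.
\end{lem}
\begin{proof}
The square of a homogeneous element of $\cP$ is the class of a manifold, so integrality follows from Gauss's lemma. Reduction kills $2$ and $x_1=-24\gamma_1$. Its image contains every $\varphi(z_n)$, by means of the classes $[N_n]$ and $Y_n^{(1)}$. Now compare Poincar\'e series using Lemma~\ref{lem:independent}.
\end{proof}

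After changing the generators of $\cP$ by decomposables, we may therefore assume that $x_n$ reduces to $\varphi(z_n)$ for all $n\geq2$.

\begin{prop}\label{prop:Lambda}
The ring $\Lambda$ has the following description.
\begin{enumerate}[(i)]
\item We have $\Lambda_{8k}=\cP_{8k}$ and $\Lambda_{8k+4}=2\cP_{8k+4}$. There are $\cP_{8*}$-linear isomorphisms
\[\eta:\cP_{8k}/2\to\Lambda_{8k+1},\qquad\partial:\cP_{8k+4}/2\to\Lambda_{8k+2},\]
with $\partial x_1=\eta^2$. In all other degrees $\Lambda$ vanishes.
\item For $n$ even and $i,j$ odd, $\bar\rho$ takes $x_n$, $x_ix_j$, $\partial x_i$ to $z_n$, $z_{ij}$, $a_i$. It kills $\eta$ and $2x_i$.
\item A torsion class of $\Omega$ that is killed by $\rho$ is a multiple of $\eta$.
\end{enumerate}
\end{prop}
\begin{proof}
Apart from the claims about $\partial$, part (i) is immediate from Theorems~\ref{thm:ABP} and~\ref{thm:stong}. Let $C\eta=S^0\cup_\eta e^2$, and work at 2. For a K-theoretic summand $X$ with $\pi_{8k+2}X\neq0$, the sequence
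\[0\to\pi_{8k+4}X\to\pi_{8k+4}(X\wedge C\eta)\to\pi_{8k+2}X\to0\]
is isomorphic to the one for $\KO$. Since $\KO\wedge C\eta\simeq\mathrm{KU}$, it is $\Z\xrightarrow{2}\Z\to\Z/2$. For the other K-theoretic summands all three groups vanish. Therefore
\begin{equation}\label{eq:Ceta}
\pi_{8k+4}(\MSpin\wedge C\eta)/\tors=\tfrac12\Lambda_{8k+4}=\cP_{8k+4}.
\end{equation}
Projection to the top cell of $C\eta$ induces the linear isomorphism $\partial$. We have $\partial x_1=\eta^2$ because $\Lambda_2=\F\{\eta^2\}$.

In degree $8k$, part (ii) follows from Equation~\ref{eq:phi} and Corollary~\ref{cor:invariants}(ii). The target of $\bar\rho$ vanishes in degrees $1$ and $8k+4$. Now let $w\in\pi_{8k+4}(\MSpin\wedge C\eta)$ represent $x\in\cP$. Its Hurewicz image in $B\otimes H_*C\eta$ has a component $c$ on the bottom cell, and its component on the top cell represents $\bar\rho(\partial x)$. Invariance says that $D_1c=0$ and that the top component is the invariant class $D_2c$. The bottom cohomology class of $C\eta$ is integral, so $\varphi(c)$ is the reduction of $x$. For $x=x_i$, applying Corollary~\ref{cor:invariants}(iii) to $c+c_i$ gives $\bar\rho(\partial x_i)=a_i$.

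The same corollary and Lemma~\ref{lem:P} show that $\bar\rho(\partial x)=0$ only if $x\in(2,x_1)$, in which case $\partial x$ is a multiple of $\eta^2$. So a class as in (iii) is a multiple of $\eta$ plus an element of $\ft$. That element is killed by $\rho$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
By Propositions~\ref{prop:pullback} and~\ref{prop:Lambda}, we can define classes in $\Omega\subset\Lambda\times B$ by
\begin{gather*}
Z_n=(x_n,z_n),\qquad Z_{ij}=(x_ix_j,z_{ij}),\qquad A_i=(\partial x_i,a_i),\\
K_i=(2x_i,0),\qquad\tau(b)=(0,\Theta b).
\end{gather*}
Together with $\eta$ they generate $\Omega$, because they generate $\Lambda$ and the $\tau(b)$ exhaust $\ft$. The relations can be checked in $\Lambda$ and $B$ separately. In $\Lambda$ they follow from Proposition~\ref{prop:Lambda}(i); note that $\partial x_i\cdot\partial x_j$ is a torsion element of a torsion-free group. In $B$ they follow from Lemma~\ref{lem:identities} and from the fact that $\Theta$ commutes with multiplication by invariants.

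Let $\tilde\Omega$ be the ring defined by the presentation. We must show that $\tilde\Omega\to\Omega$ is injective. By Equation~\ref{eq:R3}, $\tau(B)\subset\tilde\Omega$ is an ideal. The additive map $\tau:B\to\tilde\Omega$ kills $D_1B$ and $D_2B$. It also kills $z_J$ and $z_{J'}e_i$, since their images are multiples of $\tau(1)$ and $\tau(e_i)$. By Corollary~\ref{cor:invariants}(i), $\tau$ factors through $\Theta B$. So $\tau(B)$ maps isomorphically to $\ft$.

Now work modulo $\tau(B)$. The relations reduce every monomial in the generators to an integer multiple of $Z$, $\eta Z$, $A_iZ$, or $K_iZ$, where $Z$ is a monomial in the $Z_n$ and $Z_{jk}$. They also allow the odd subscripts in such an expression to be permuted at will. Hence $\tilde\Omega/\tau(B)$ is spanned by one element for each monomial in the four groups of Proposition~\ref{prop:Lambda}(i), and those in degrees $8k+1$ and $8k+2$ are killed by 2. So $\tilde\Omega/\tau(B)\to\Lambda$ is an isomorphism.
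\end{proof}

\begin{ex}
In degrees 10 through 14, $B$ is one-dimensional, so $(a_3,\ldots,e_3)=(q_{10},\ldots,q_{14})$. The relation $A_3^2=\tau(q_{12}q_{14})$ identifies the $\Z/2$ in dimension 20, the first Eilenberg--Mac Lane summand of $\MSpin$, as the square of a 10-manifold.
\end{ex}

\section{Explicit representatives of generators}\label{sec:manifolds}
We first realize $\Theta$ geometrically. The extra bundle $E$ below may be ignored until Section~\ref{sec:spinch}.

\begin{setup}\label{setup:Sigma}
Let $P$ be a closed manifold with an oriented bundle $E$, and let $\delta:=\det TP$. The bundle $\zeta:=TP\oplus E\oplus\delta^{\oplus3}$ is orientable. Let $r$ be its rank, and let $\pi:\hat P\to P$ be its real projectivization, with tautological line bundle $\lambda$. Define
\[\Sigma(P)\subset\hat P\]
to be the zero locus of a transverse section of $\delta\oplus\lambda^{\oplus(r+4)}$. It has dimension $\dim P-6$.
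\end{setup}

\begin{lem}\label{lem:Sigma}
The virtual bundle $\xi:=T\hat P+E-\delta-(r+4)\lambda$ is Spin and restricts to $T\Sigma(P)+E$. There is a class $\nu\in H_*\hat P$ such that $\pi_*\nu=[P]$ and $\Theta\nu=[\Sigma(P)]$, where $\Theta$ acts through the Thom isomorphism with $H_*(\hat P^E)$.
\end{lem}
\begin{proof}
Stably, $\xi=\zeta+(\zeta\otimes\lambda-r\lambda)-4\delta-4\lambda$. Since $\zeta$ is orientable, the term in parentheses has the same $w_1$ and $w_2$ as $\zeta$. So $\xi$ is Spin.

Write $\lambda$ and $\delta$ also for the first Stiefel--Whitney classes. The antipode fixes the top class of $\A_1$. So Atiyah duality identifies the action of $\Theta$ on $H_*(\hat P^E)$ with that of $\Sq^2\Sq^2\Sq^2$ on the cohomology of the Thom spectrum of $-T\hat P-E$. As $\xi$ is Spin, this cohomology is the $\A_1$-module $H^*\hat P\cdot\delta^{-1}\lambda^{-r-4}$, in which $[\Sigma(P)]$ corresponds to $\delta^0\lambda^0$. Applying $\Sq^2$ three times gives
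\[\delta^{-1}\lambda^{-5}\mapsto\delta^{-1}\lambda^{-3}+\lambda^{-4}+\delta\lambda^{-5}\mapsto\lambda^{-2}+\delta^2\lambda^{-4}\mapsto1+\delta^4\lambda^{-4}.\]
Let $\nu$ correspond to $\delta^{-1}\lambda^{-5}\sum(\delta/\lambda)^{4j}$, summed over $0\leq4j\leq\dim P$. This is defined because $r>\dim P$. Fourth powers commute with $\A_1$, so the sum for $\Theta\nu$ telescopes to 1. The leftover term vanishes, since it contains a power of $\delta$ larger than $\dim P$. Finally, $\nu$ is Poincar\'e dual to $\sum\delta^{4j}\lambda^{r-1-4j}$, and only the term $j=0$ survives integration along the fiber of $\pi$.
\end{proof}

\begin{defn}\label{def:R}
Equip $\RP^a\times\RP^b$ with the 3-plane bundle $L\oplus L'\oplus(L\otimes L')$, where $L,L'$ are the tautological line bundles. Let
\[P=P_0\times P_1\times\cdots\times P_\ell,\qquad\dim P\geq7,\]
where each $P_j$ with $j\geq1$ is of this form and is labeled by an odd integer $m_j\geq3$. For $k=1$, let $P_0$ be a point and $E=0$. For $k=2$, let $P_0=\RP^a$ and $E=L\oplus L$. For $k=3$, let $P_0=\RP^a\times\RP^b$ with $E$ its 3-plane bundle. Define $R(P)$ to be the fiber product of the pullbacks of $Y_{m_1}(P_1),\ldots,Y_{m_\ell}(P_\ell)$ to $\Sigma(P)$. By Lemma~\ref{lem:Sigma}, $TR(P)\oplus E$ admits a Spin structure. Choosing one gives a class in $\pi_*M_k$.
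\end{defn}

\begin{prop}\label{prop:R}
The classes $[R(P)]$ are torsion, and their images under $\rho$ span $\Theta B_{(k)}$.
\end{prop}
\begin{proof}
The tangent bundle of $\Sigma(P)$ and all the auxiliary bundles on it are virtual sums of real line bundles, so their rational characteristic classes vanish. As $\dim\Sigma(P)>0$, integrating along the fiber shows that all rational characteristic numbers of $R(P)$ vanish.

Let $B_+$ be the augmentation ideal of $B$. The maps $y_{m_j}$ take values in $B_+$. Multiplying them together gives an $\A_1$-linear map
\[\Phi:B\otimes H_*\BSO(3)^{\otimes\ell}\otimes H_*T_k\to B_+^\ell\otimes H_*T_k.\]
Push $\nu$ forward along $\xi$, the $\ell$ three-plane bundles, and $E$. This gives a class $\tilde\nu$ in the source of $\Phi$ with $\tilde\nu\equiv1\otimes[P]$ modulo $B_+$. By Lemma~\ref{lem:Sigma},
\[\rho[R(P)]=\Phi(\Theta\tilde\nu)=\Theta\Phi(\tilde\nu),\qquad\Phi(\tilde\nu)\equiv\Phi(1\otimes[P])\pmod{B_+^{\ell+1}}.\]
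The classes $[P_j]$ span $H_*\BSO(3)$, and the classes $[P_0]$ span $H_*T_k$. So if we allow $P$ of every dimension, Lemma~\ref{lem:generate} shows that the $\Phi(1\otimes[P])$ span $(B_+^\ell/B_+^{\ell+1})\otimes H_*T_k$. Hence the $\Phi(\tilde\nu)$ span $B_{(k)}$. Those with $\dim P\leq6$ have $\Theta\tilde\nu=0$, because $\Sq^2\Sq^2\Sq^2$ kills the Thom class of an oriented bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
Let $\Omega'\subset\Omega$ be the subring generated by the listed manifolds. It suffices to show that $\Omega'=\Omega$ after localizing at each prime.

At an odd prime $l$, the ring $\Omega$ agrees with oriented cobordism. It is polynomial, and a $4i$-manifold is a generator when $s_i(p)$ has $l$-adic valuation 1 if $2i+1$ is a power of $l$, and valuation 0 otherwise \cite{Sto68}. For $i=1$, the K3 surface has $s_1(p)=-48$. For $n=2i+1\geq5$, the hypersurfaces in (iv) with $a+b=n$ are Spin and have $s_i(p)=-2^b\binom na$. Every $\binom na$ with $2\leq a\leq n-2$ occurs in this way. If $n=l^r$, then $\binom n{2l^{r-1}}$ has valuation 1. Otherwise Lucas's theorem shows that one of these binomial coefficients is prime to $l$, as the odd number $n$ is not of the form $l^r+1$.

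Now localize at 2. We first show that $\Omega'\to\Lambda$ is onto, by induction on the degree. Put $x_1'=x_1$, $x_n'=[N_n]$ for $n$ even, and $x_m'=Y_m^{(1)}$ for odd $m\geq3$. By Lemma~\ref{lem:P}, these are polynomial generators of $\cP$. So $\Lambda$ is generated by $\eta$, the $x_n'$, and the classes $2x_i'$, $\partial x_i'$, $x_i'x_j'$ for $i,j$ odd.

The classes $\eta$, $x_n'$, and $2x_i'$ are on our list. The manifolds in (i) generate $\Omega_8$ \cite{Mil63}, which accounts for $x_1^2$. Since $\rho[Y_m(S^2)]=a_m$, the class of $Y_m(S^2)$ in $\Lambda$ differs from $\partial x_m'$ by a multiple of $\eta$. On $G_1$ we have $p_1(TG_1)=2p$ and $p^2=1$. On $\HP^2$ we have $p_1(T\HP^2)=2u$ and $p=4u$, where $u^2=1$. Therefore
\begin{align*}
[Y_m(G_1)]&=[G_1]Y_m^{(0)}+2\gamma_1Y_m^{(1)}+Y_m^{(2)},\\
[Y_m(\HP^2)]&=[\HP^2]Y_m^{(0)}+8\gamma_1Y_m^{(1)}+16Y_m^{(2)}.
\end{align*}
For a fiber product, the two series $\sum Y^{(k)}p^k$ are multiplied. Eliminating $Y^{(2)}$ and using $x_1=-24\gamma_1$, we obtain
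\begin{align*}
x_1x_m'&=[Y_m(\HP^2)]-[\HP^2]Y_m^{(0)}-16\big([Y_m(G_1)]-[G_1]Y_m^{(0)}\big),\\
x_m'x_{m'}'&=[Y_m(G_1)\times_{G_1}Y_{m'}(G_1)]-[Y_m(G_1)]Y_{m'}^{(0)}-Y_m^{(0)}[Y_{m'}(G_1)]+[G_1]Y_m^{(0)}Y_{m'}^{(0)}.
\end{align*}
Each term on the right is a multiple of a listed manifold or a product of Spin manifolds of lower dimension. This completes the induction, and so $\Omega=\Omega'+\ft$.

By Propositions~\ref{prop:R} and~\ref{prop:Lambda}(iii), each element of $\ft$ is a sum of classes $[R(P)]$ plus a multiple of $\eta$. Since $\eta\ft=0$, we have $\eta\Omega=\eta\Omega'$. Hence $\ft\subset\Omega'$.
\end{proof}

\begin{rem}
Apart from the first three, every manifold in Theorem~\ref{thm:manifolds} has a metric of positive scalar curvature. Each is either Fano or a bundle with compact structure group whose fiber is a product of quaternionic projective spaces. The quotient of $\Omega$ by these manifolds is $\pi_*\ko$. So the kernel of $\Omega\to\pi_*\ko$ is represented by manifolds of positive scalar curvature. This is Stolz's theorem \cite{Stz92}, now with explicit representatives.
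\end{rem}

\section{$\Spin^c$ and $\Spin^h$ cobordism}\label{sec:spinch}
In this section everything is localized at 2.

\subsection{The Spin$^c$ cobordism ring}
Let $B^c$ be the polynomial algebra on the $u_n$ with $\alpha(n)\geq3$ and the $u_n^2$ with $\alpha(n)\leq2$, modulo the generators $u_1^2,u_3^2,u_7,u_{15},\ldots$. The derivations $Q_0$ and $Q_1$ act on it by Equation~\ref{eq:Q}. Give complex manifolds their usual Spin$^c$ structures, and let $v:=[\CP^1]$.

\begin{thm}\label{thm:spinc}
There is an isomorphism of rings
\[\Omega^c\cong\Z_{(2)}[v,\CP^2,\CP^4,\CP^6,\ldots]\oplus Q_0Q_1B^c.\]
The first summand is a subring, and the second is an ideal whose product is that of $B^c$. On this ideal $v$ acts by zero and $\CP^{2i}$ acts by multiplication by $([t^{2i}]\,g(t)^{2i+1})^2$. The ideal is spanned by the manifolds $R(P)$ with $k=2$.
\end{thm}
\begin{proof}
The ring $H^*\BSpin^c$ is polynomial on the $w_n$ with $n\geq2$ and $n\neq2^k+1$ for $k\geq1$ \cite{Sto68}. The class $s_n(w)$ vanishes in it when $\alpha(n)\leq2$, and $Q_0$ and $Q_1$ kill the Thom class. So Lemmas~\ref{lem:bspin} and~\ref{lem:induced} and Proposition~\ref{prop:pullback} hold with the same proofs if we replace $B$ by $B^c$, $\A_1$ by the exterior algebra on $Q_0,Q_1$, and $\Theta$ by $Q_0Q_1$. This identifies the torsion ideal $\ft$ and its products. The last assertion follows from Proposition~\ref{prop:R}.

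It remains to compute $\Lambda^c$. Up to a unit, $v$ is a composite $S^2\to C\eta\to\MSpin^c$ whose first map has degree 2 on the top cell. Thus $vf$ is obtained by composing this first map with an extension of $f$ over a suspension of $C\eta$. Changing the extension changes the result by a multiple of 2. So modulo 2, $v$ acts on the wedge in Theorem~\ref{thm:ABP} as the Bott element of $\ku$ does. It follows that $\Lambda^c/(2,v)$ has one basis element in degree $4|J|$ for each partition $J$. The monomials in the $\CP^{2i}$ form a basis, since their Pontryagin numbers are independent modulo 2. Hence $v$ and the $\CP^{2i}$ generate $\Lambda^c$, and they are algebraically independent by a count of ranks.
\end{proof}

\subsection{The $\Omega$-module structure of Spin$^h$ cobordism}
Let
\[\cS:=\Lambda^c_{4*}=\Z_{(2)}[v^2,\CP^2,\CP^4,\ldots].\]
Since $\eta=0$ in $\Omega^c$, Equation~\ref{eq:Ceta} shows that $\cP\subset\cS$. Comparing the signature and $c_1^2$ gives $x_1=9v^2-8[\CP^2]$, so $x_1\equiv v^2$ modulo $2\cS$.

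\begin{setup}\label{setup:real}
Let $X$ be a monomial in $\cS_{8k+4}$, regarded as a complex manifold of dimension $n\equiv2\pmod4$. If $X$ has a factor $\CP^1$, let $X/\iota$ be its quotient by the involution that is antipodal on one such factor and is complex conjugation on all other factors. If it has none, let $T(X)$ be the mapping torus of complex conjugation.

Let $N$ be either of these manifolds, and let $a\in H^1N$ classify the double cover $X\to X/\iota$ or $X\times S^1\to T(X)$. The complex determinant of $TX$ descends to a 2-plane bundle $L$ on $N$ with $w_1(L)=a$. The splitting principle for bundles with an antilinear involution gives
\[w_1(N)=na=0,\qquad w_2(N)=w_2(L)+\tbinom n2a^2=w_2(L)+a^2.\]
So $N$ has a Spin$^h$ structure with $E=L\oplus\det L$, and $w_3(N)=w_3(E)=a\,w_2(L)$. Rationally, $[X/\iota]=\frac12[X]$.
\end{setup}

By Proposition~\ref{prop:pullback}, the $\Omega$-module $\Omega^h$ is determined by the $\Lambda$-module $\Lambda^h$ and the map $\bar\rho$. The next theorem gives both. That $\Omega^c_{4n}\to\Omega^h_{4n}$ is an isomorphism away from 2 is due to Debray and Krulewski \cite{DK24}.

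\begin{thm}\label{thm:spinh}
The module $\Lambda^h$ has the following description.
\begin{enumerate}[(i)]
\item Inside $\Omega^h\otimes\Q$, we have $\Lambda^h_{8k}=\cS_{8k}$ and $\Lambda^h_{8k+4}=\cS_{8k+4}+\frac12x_1\cS_{8k}$. Here $\Lambda_{4*}$ acts through the inclusion $\cP\subset\cS$.
\item There are $\cP_{8*}$-linear isomorphisms
\[\cS_{8k+4}/2\xrightarrow{\ \omega\ }\Lambda^h_{8k+5}\xrightarrow{\ \eta\ }\Lambda^h_{8k+6}.\]
In all other degrees $\Lambda^h$ vanishes.
\item Let $m=f+\frac12x_1f'$ with $f\in\cS_{8k+4}$ and $f'\in\cS_{8k}$, and let $x\in\cP_{8l+4}$. Then $\eta m=\omega(x_1f')$ and $\partial x\cdot m=\eta\,\omega(xf')$. The products not determined by these rules vanish for degree reasons.
\item The map $\bar\rho$ kills multiples of $\eta$. It takes $X$, $\frac12X$, and $\omega(X)$ to the classes of $\rho(X)$, $\rho(X/\iota)$, and $\rho(T(X))$, for the monomials $X$ for which these are defined.
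\item As a module over $\Z_{(2)}[\eta]$, the group $\Omega^h$ is generated by the monomials in $\cS$, the manifolds $X/\iota$ and $T(X)$, and the manifolds $R(P)$ with $k=3$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: the lattices.} The map $\BSO(2)\to\BSO(3)$ is an isomorphism on integral homology modulo torsion in degrees $4n$. The same is therefore true of $\MSpin^c\to\MSpin^h$. We compare the indices of the two Hurewicz images in this common lattice, one summand at a time. In degree $4j$, the indices are as follows:
\[\begin{array}{c|cccc}
&\ku&\ko&\ksp&F\\ \hline
j=0&1&1&1&1\\
j\text{ odd}&2^{2j}&2^{2j+1}&2^{2j-1}&2^{2j}\\
j>0\text{ even}&2^{2j}&2^{2j}&2^{2j}&2^{2j-1}
\end{array}\]
The first two columns are classical, and the exponents are the Adams filtrations of the generators. For the third, $\ko\to\ksp$ is an isomorphism on homology modulo torsion and on $\pi_{8*}$, and has index 4 on $\pi_{8*+4}$. For the fourth, $F\to\ko$ has index 2 on homology modulo torsion.

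By Theorem~\ref{thm:ABP}, it follows that $\cS_{8k}=\Lambda^h_{8k}$, and that $\cS_{8k+4}$ has index $2^s$ in $\Lambda^h_{8k+4}$. Here $s$ is the number of partitions $J$ with $|J|\leq2k$, which is the rank of $\cS_{8k}$. The manifolds $X/\iota$ show that $\Lambda^h_{8k+4}$ contains $\cS_{8k+4}+\frac12v^2\cS_{8k}$. This already contains $\cS_{8k+4}$ with index $2^s$, which proves (i).

\emph{Step 2: the Bott class.} Let $\sigma\in\pi_7S^0$ be the Hopf map. Let $\beta\in\Omega_8$ be a composite $S^8\to C\sigma\to\MSpin$, where the first map has degree 16 on the top cell and the second extends the unit. Its image $\beta_{\ko}\in\pi_8\ko$ is a generator, by the value of the $e$-invariant on $\sigma$. Its Pontryagin numbers are even, so $\beta\equiv x_1^2$ modulo $2\cP$ by Lemma~\ref{lem:P}. The wedge in Theorem~\ref{thm:ABP}(iii) is a $\ko$-module. The argument used for $v$ in Theorem~\ref{thm:spinc} shows that $\beta$ and $\beta_{\ko}$ act on $\Omega^h$ in the same way modulo 16. In particular, $\beta$ acts injectively on $\Lambda^h_{8k+5}$ and $\Lambda^h_{8k+6}$.

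\emph{Step 3: the map $\omega$.} Embed the homotopy of each K-theoretic summand in $\pi_*\KSp$. In degree $8k+4$, the image is everything for $|J|\leq2k$ and has index 2 for $|J|=2k+1$. In degree $8k+5$, it is everything for $|J|\leq2k+1$. The other summands vanish in these degrees.

If $f\in\cS_{8k+4}$, then $\beta f$ is divisible by 2 in $\Lambda^h$, by (i) and Step 2. So the same is true of $\beta_{\ko}f$, and every component of $f$ is divisible by 2 in $\pi_{8k+4}\KSp$. Comparing indices gives
\[\cS_{8k+4}=\bigoplus_{|J|\leq2k+1}2\pi_{8k+4}\KSp.\]
Define $\omega(f):=\eta\cdot(f/2)$, computed in these copies of $\pi_*\KSp$. Then $\omega$ induces an isomorphism $\cS_{8k+4}/2\cong\Lambda^h_{8k+5}$, and $\omega(2m)=\eta m$ for $m\in\Lambda^h_{8k+4}$. By Step 2, $\omega(f)$ is the unique class with
\[\beta\cdot\omega(f)=\eta\cdot\tfrac12\beta f.\]
This description shows that $\omega$ is $\cP_{8*}$-linear. The rest of (ii) is read off from $\pi_*\KSp$.

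The first formula of (iii) is $\omega(2m)=\eta m$. For the second, multiply by $\beta$ and use $\beta\,\partial x=\partial(x_1^2x)=\eta^2x_1x$. This gives
\[\beta\,\partial x\cdot m=\eta\,\omega(2x_1xm)=\eta\,\omega(x_1^2xf')=\beta\,\eta\,\omega(xf'),\]
and $\beta$ is injective.

\emph{Step 4: the mapping tori.} For (iv), we must compare $\omega(X)$ with $T(X)$. The subgroup $\eta\Lambda^h_{8k+4}\subset\Lambda^h_{8k+5}$ consists of the summands with $|J|\leq2k$. The remaining summands are the groups $\pi_1F$ with $|J|=2k+1$, and $\bar\rho$ is injective on their sum.

We take the splitting constructed in \cite[\S5]{BM23}. In it, the two generators of the $J^{\text{th}}$ copy of $H^*F$ pull back to $p_JU$ and $\beta_Jw_3U$. Here $U$ is the Thom class and $\beta_J$ is a characteristic class with $\Sq^2\beta_J=p_J$. So the $J^{\text{th}}$ component of $\omega(X)$ is $p_J[X]$ modulo 2. The class $a$ is dual to a fiber $X\subset T(X)$. By Setup~\ref{setup:real} and the Wu formula, the $J^{\text{th}}$ component of $T(X)$ is
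\[(\beta_Jw_3)[T(X)]=(\beta_Jw_2)[X]=(\Sq^2\beta_J)[X]=p_J[X].\]
Thus $\omega(X)\equiv[T(X)]$ modulo $\eta\Lambda^h$, which proves (iv).

\emph{Step 5: generators.} We have $\omega(v^2X')=\eta\cdot\frac12v^2X'$. So by the previous steps, the monomials and the manifolds $X/\iota$ and $T(X)$ generate $\Lambda^h$ over $\Z_{(2)}[\eta]$. By Step 4, a torsion class of $\Omega^h$ killed by $\rho$ is a multiple of $\eta$. Part (v) now follows from Proposition~\ref{prop:R}, as in the last paragraph of the proof of Theorem~\ref{thm:manifolds}.
\end{proof}

\section{Further problems}\label{sec:problems}
Our generating sets contain redundancies. For example, $\tau(z_nb)=Z_n\tau(b)$ is decomposable.

\begin{prob}
Find a minimal set of generators of $\Omega$, or the Poincar\'e series of its indecomposables. By Theorem~\ref{thm:ring}, this is a question in the invariant theory of $\A_1$ acting on $B$.
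\end{prob}

Proposition~\ref{prop:R} produces the Eilenberg--Mac Lane part in the same way for Spin, Spin$^c$, and Spin$^h$. The construction should adapt to non-orientable twists.

\begin{prob}
Determine the $\Omega$-module structure of $\mathrm{Pin}^\pm$ and $\mathrm{Pin}^{h\pm}$ cobordism, and find explicit generators.
\end{prob}

\end{document}
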